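\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ch}{ch}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\wC}{\widetilde{C}}
\newcommand{\git}{/\!\!/}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\begin{document}
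\title{A twelve-dimensional irreducible symplectic orbifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S$ be a very general K3 double cover of a del Pezzo surface of degree two. We show that a suitable component of the moduli space of skew-Hermitian one-dimensional sheaves on $S$ is a projective irreducible symplectic orbifold of dimension twelve. Its smooth locus is simply connected, its singular locus has codimension eight and its second Betti number is at least $16$. Hence Beauville's two series do not exhaust the terminal irreducible symplectic orbifolds of dimension greater than ten.

MSC: 14J42, 14D20, 14J28, 14H40
\end{abstract}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
A compact Kähler orbifold is called \emph{irreducible symplectic} if its smooth locus is simply connected and carries a holomorphic two-form which is nondegenerate and unique up to scalars. Campana \cite{Cam} proved that these spaces, together with tori and Calabi--Yau orbifolds, are the building blocks of all compact Kähler orbifolds with vanishing first Chern class. The basic problem is to find out which of them exist. Many examples, such as symmetric powers of K3 surfaces, are merely contractions of smooth ones. One therefore looks for \emph{terminal} examples, that is, those whose singular locus has codimension at least four.

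The known smooth examples are the two series of Beauville \cite{Bea} and the manifolds of dimensions six and ten found by O'Grady \cite{OG1,OG2}. Singular terminal examples go back to Fujiki \cite{Fuj}, and more were constructed in \cite{MT,Men,BGMM}. Recently Marquand \cite{Mar} found an irreducible symplectic sixfold with $120$ isolated quotient singularities. As far as we know, all the singular terminal examples in the literature have dimension four or six. Moduli spaces of sheaves with non-primitive Mukai vector give terminal symplectic varieties of arbitrarily large dimension \cite{KLS}, but these are not orbifolds. This leaves the question whether, beyond the dimension of O'Grady's tenfold, there is any terminal irreducible symplectic orbifold outside the two series.

We answer this question by constructing one of dimension twelve (Theorem \ref{thmmain}). It is singular in codimension eight, with local groups $\ZZ/2$ and $(\ZZ/2)^2$. It has no symplectic resolution, no smoothing and no nontrivial quasi-étale cover. Our construction does not address the corresponding question for manifolds.

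Let $S$ be a K3 surface with an antisymplectic involution $\iota$. Composing $\iota^\star$ with duality gives a symplectic involution on moduli spaces of one-dimensional sheaves. Markushevich and Tikhomirov \cite{MT} used it to define relative Prym varieties, which were studied further in \cite{ASF,BCG}. We use the same involution but another fixed component, on which every support curve contains the fixed curve $R$ of $\iota$. The obstacle to obtaining an orbifold lies over the non-reduced curves. There a self-dual sheaf may have an isotropic subsheaf of the same slope, and this leads to infinite stabilisers. We exclude such subsheaves by comparing two deformation invariants. One is Mumford's parity of $h^0$ \cite{Mum}, which Sorger \cite{Sor} extended to self-dual sheaves on surfaces. The other is a theta characteristic on $R$, given by a Pfaffian construction of the kind used by Laszlo and Sorger \cite{LS}. An isotropic subsheaf of the same slope forces the parity of the sheaf to equal that of its theta characteristic. We choose a component on which the two differ.

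\medskip\noindent\emph{Notations and Conventions:}
\begin{itemize}
\item We work over $\CC$. An orbifold is a normal complex space with quotient singularities.
\item The \emph{support} of a pure one-dimensional sheaf on a smooth surface is the divisor defined by the determinant of a locally free resolution of length one. The fibre of a sheaf $F$ at $x$ is written $F(x)$.
\item For semistable sheaves, their moduli and Mukai's symplectic form we refer to \cite{HL}.
\end{itemize}

\section{The geometric set-up}\label{secsetup}
Let $T$ be a del Pezzo surface of degree two with canonical class $K$, and let $B\in|-2K|$ be a smooth curve. The double cover $\pi\colon S\to T$ branched along $B$ is a K3 surface. Its covering involution $\iota$ satisfies $\iota^\star\sigma=-\sigma$, where $\sigma$ is the holomorphic two-form. The ramification curve $R\cong B$ is ample of genus three, and
\[
\OO_S(R)\cong\pi^\star\OO_T(-K),\qquad R^2=4,\qquad \OO_R(R)\cong\omega_R.
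\]
These surfaces form Nikulin's twelve-dimensional family with invariants $(r,a,\delta)=(8,8,1)$, see \cite{Nik,MT}. We take $(T,B)$ very general, so that
\[
\Pic S=\pi^\star\Pic T
\]
has rank eight. In particular $\iota$ acts trivially on $\Pic S$, and $\deg Y:=\frac12R\cdot Y$ is an integer for every divisor $Y$. The Hodge index theorem reads
\begin{equation}\label{eqhodge}
Y^2\leq(\deg Y)^2.
\end{equation}
We call an effective divisor of degree one a \emph{line}.

\begin{lem}\label{lemline}
Every line $E$ is a smooth rational curve, and there is a line $E'$ with $E+E'\sim R$.
\end{lem}
\begin{proof}
A line is integral, so $E^2\geq-2$. If $E\sim\pi^\star\gamma$, then $\gamma^2\equiv K\cdot\gamma$ is odd and $E^2=2\gamma^2$. Now \eqref{eqhodge} gives $E^2=-2$. The class $R-E$ has square $-2$ and degree one, so it is effective.
\end{proof}

Let $y$ be the equation of $R$. The eigenspaces of $\iota$ on $H^0(S,\OO_S(3R))$ are $H^0(T,-3K)$ and $y\cdot H^0(T,-2K)$. Thus the invariant members of $|3R|$ form two disjoint linear subspaces. The multiplicity of $R$ is even on the first and odd on the second. We will use the second one,
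\[
\Pi:=\{R+\wC \mid C\in|-2K|\}\cong\PP^6,\qquad \wC:=\pi^\star C,
\]
and identify it with $|-2K|$. Let $\Pi^\circ\subset\Pi$ be the open set where $\wC$ is integral and meets $R$ transversally in at least one point. Let $U\subset\Pi^\circ$ be the open set where $C$ is smooth and transverse to $B$. For $C\in U$ the curve $C$ has genus three, and $\wC\to C$ has eight branch points.

\begin{lem}\label{lemcodim}
The complement of $\Pi^\circ$ in $\Pi$ has codimension at least two.
\end{lem}
\begin{proof}
An integral curve $C'\subset T$ of anticanonical degree $e$ satisfies
\[\dim|C'|=\tfrac12(C'^2+e)\leq\tfrac14e^2+\tfrac12e.\]
For $e=1,2,3$ this dimension is at most $0,2,3$ respectively. As $-2K$ has degree four, its non-integral members form a family of dimension at most four. If $C\neq B$ is integral and $\wC$ is not, then $\wC=Z+\iota Z$ with $Z\in|R|\cong\PP^3$.

The restriction $H^0(T,-2K)\to H^0(B,\omega_B^2)$ is surjective. So it remains to show that the divisors in $|\omega_B^2|\cong\PP^5$ without a point of multiplicity one form a family of dimension at most three. Such a divisor is either supported on at most three points, or it is twice a member of $|\omega_B\otimes\eta|$ with $\eta^2\cong\OO_B$. The latter systems have dimension at most two.
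\end{proof}

\begin{lem}\label{lemcoinv}
For $C\in U$, the coinvariants of the monodromy action of $\pi_1(U)$ on $H_1(\wC,\ZZ)$ vanish.
\end{lem}
\begin{proof}
By Lemma \ref{lemcodim} a general pencil lies in $\Pi^\circ$. The corresponding family of curves $\wC$ has integral fibres and a section, and its total space is a blow-up of $S$, hence simply connected. So $H_1(\wC,\ZZ)$ is generated by vanishing cycles.

Fix a singular fibre, and let $Z\subset\wC$ be the union of the Milnor fibres of its singular points. If $t$ is the local monodromy, then $t-1$ is the composite
\[
H_1(\wC)\longrightarrow H_1(Z,\partial Z)\xrightarrow{\ \mathrm{var}\ }H_1(Z)\longrightarrow H_1(\wC).
\]
The singular fibre is irreducible, so $\wC\setminus Z$ is connected and the first map is surjective. The variation map of an isolated hypersurface singularity is an isomorphism over $\ZZ$, see \cite[Ch.~2]{AGV}. Hence every vanishing cycle of this fibre lies in the image of $t-1$.
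\end{proof}

\section{Skew sheaves}\label{secskew}
For a pure one-dimensional sheaf $F$ on $S$ with support $Y$ we put
\[
DF:=\iota^\star\mc{E}xt^1(F,\OO_S)=\iota^\star\mc{H}om(F,\OO_S(Y)/\OO_S).
\]
The functor $D$ is exact on such sheaves and commutes with base change in flat families. Evaluation identifies $D^2F$ with $F$. Serre duality gives $h^0(DF)=h^1(F)$ and $\chi(DF)=-\chi(F)$.

\begin{defi}
A \emph{skew sheaf} is a pure one-dimensional sheaf $F$ together with an isomorphism $\varphi\colon F\to DF$ such that $D\varphi=-\varphi$.
\end{defi}

A skew sheaf has $\chi(F)=0$ and $\iota$-invariant support $Y$. On invariant open sets, $\varphi$ is the same as a perfect pairing
\[
b\colon F\times F\longrightarrow\OO_S(Y)/\OO_S,\qquad b(t,s)=-\iota^\star b(s,t),
\]
which is $\OO_S$-linear in the second variable. We write $\perp$ for orthogonal direct sums.

\begin{exa}\label{exaskew}
a) Let $Y\supset R$ be a reduced invariant curve, and let $F$ be a line bundle on $Y$ with $F\otimes\iota^\star F\cong\OO_Y(Y)$. The curve $Y$ is connected, so the resulting pairing is unique up to a scalar. Its restriction to $R$ is symmetric, and $\iota$ acts on $\OO_R(Y)$ by $-1$. Hence $F$ is a skew sheaf. In particular, the skew sheaves with support $R$ are the theta characteristics of $R$.

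b) For every pure one-dimensional sheaf $G$, the evaluation pairing makes $\mathbb{H}(G):=G\oplus DG$ a skew sheaf in which both summands are isotropic.
\end{exa}

For a matrix $A$ of functions we write $A^*$ for the transpose of $\iota^\star A$.

\begin{lem}\label{lemlocal}
Near a point $x\in R$, every skew sheaf has a presentation
\begin{equation}\label{eqpres}
F=\coker(A\colon\OO^m\to\OO^m),\qquad A^*=-A,\qquad b(s,t)=s^*A^{-1}t.
\end{equation}
The same holds in flat families.
\end{lem}
\begin{proof}
Choose a presentation matrix $A_0$ with $A_0(x)=0$. Lift the Gram matrix of $b$ on the chosen generators to a meromorphic matrix $J$ with $J^*=-J$. Then $u:=JA_0$ is regular. Its rows generate the module of row vectors modulo the rows of $A_0$, because $\varphi$ is surjective. By Nakayama's lemma $u$ is invertible. Take $A:=J^{-1}=A_0u^{-1}$.
\end{proof}

\begin{cor}\label{corfibre}
If $F$ is a skew sheaf, then the parity of $\dim F(x)$ is the same for all $x\in R$. In particular no skew sheaf has a line as its support.
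\end{cor}
\begin{proof}
Along $R$ the matrix $A$ is skew-symmetric, so it has even rank. A pure sheaf whose support is a line $E$ is a line bundle on $E$. Its fibre has dimension one at the points of $E\cap R$ and vanishes at the other points of $R$.
\end{proof}

We now define the two invariants.

\begin{prop}\label{proppf}
Every skew sheaf $F$ with support $Y$ determines a line bundle $\Pf(F)$ on $R$ with $\Pf(F)^2\cong\OO_R(Y)$. It has the following properties.
\begin{enumerate}[a)]
\item Its isomorphism class is locally constant in flat families.
\item If $\dim F(x)=1$ for all $x\in R$, then $\Pf(F)\cong F|_R$.
\item $\Pf(F\perp F')\cong\Pf(F)\otimes\Pf(F')$.
\item $\Pf(\mathbb{H}(G))\cong(\det G)|_R$.
\end{enumerate}
\end{prop}
\begin{proof}
The fibre of $\Pf(F)$ at $x\in R$ is $\det F(x)$. Take a presentation \eqref{eqpres} and regard $A(x)$ as an element of $\bigwedge^2\CC^m$, of rank $2e$ say. Then $A(x)^{\wedge e}/e!$ generates $\det(\im A(x))$, and the wedge product with it identifies $\det F(x)$ with $\bigwedge^m\CC^m=\CC$. We use these identifications as local trivialisations. We must check that the transition function between presentations $A$ and $A'$ is holomorphic, and that its square is the restriction of the unit $\det A'/\det A$ to $R$.

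Near a given point $x_0$, two presentations are related by operations of three kinds. The first is a change of generators, $A'=hAh^*$. Its transition function is $\det h$. The second is the addition or removal of an invertible diagonal block. For the addition, the transition function is the Pfaffian of that block. By these two operations we may assume that $A(x_0)=A'(x_0)=0$ and that both presentations use the same generators. Then $A'^{-1}=A^{-1}+k$ for a regular matrix $k$ with $k^*=-k$. Near $x_0$ put
\[A_s:=A(1+skA)^{-1},\qquad 0\leq s\leq1,\]
so that $A_0=A$ and $A_1=A'$. For $x\in R$ the skew-symmetric matrices $A_s(x)$ all have the same image. The ratio $A_s(x)^{\wedge e}/A(x)^{\wedge e}$ is continuous in $s$, equals $1$ at $s=0$, and has square $\det(1+skA)(x)^{-1}$. So the transition function is the holomorphic square root of $\det(1+kA)^{-1}$ which equals $1$ at $x_0$.

The construction applies equally to families. The bundle $\OO_R(Y)$ is locally constant in a family and has only finitely many square roots, which gives a). Properties b) and c) follow from the definition. For d), choose a locally free resolution $0\to V_1\to V_0\to G\to0$. It induces a global presentation of $\mathbb{H}(G)$ of the form \eqref{eqpres}, with bundle of generators $V_0\oplus\iota^\star V_1^\vee$. The determinant of this bundle restricts to $(\det G)|_R$.
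\end{proof}

\begin{prop}\label{propparity}
The parity of $h^0(F)$ is locally constant in flat families of skew sheaves.
\end{prop}
\begin{proof}
Multiplication by $\sigma$ followed by the residue identifies $\OO_S(Y)/\OO_S$ with $\omega_Y$. Since $\iota^\star\sigma=-\sigma$, the resulting $\omega_Y$-valued pairing $b'$ satisfies $b'(t,s)=\iota^\star b'(s,t)$. Locally on the base of the family, a general pencil of very ample curves on $T$ defines a finite $\iota$-invariant morphism $\rho\colon Y\to\PP^1$. By duality for $\rho$, the trace of $b'$ is a nondegenerate symmetric $\omega_{\PP^1}$-valued form on the vector bundle $\rho_\star F$. For such bundles the parity of $h^0$ is a deformation invariant by Mumford's theorem \cite{Mum}.
\end{proof}

\begin{defi}
Let $F$ be a skew sheaf with support in $\Pi$. Its \emph{type} is the pair $(\theta(F),\varepsilon(F))$, where
\[
\theta(F):=\Pf(F)\otimes\omega_R^{-1},\qquad
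\varepsilon(F):=h^0(F)+h^0(\theta(F))\in\ZZ/2.
\]
\end{defi}
As $\Pf(F)^2\cong\omega_R^3$, the line bundle $\theta(F)$ is a theta characteristic. By Propositions \ref{proppf} and \ref{propparity} the type is locally constant in families.

\begin{exa}\label{exatriple}
Let $\theta$ be a theta characteristic of $R$. Choose $\alpha,\beta\in\Pic^0(R)[2]$ with nontrivial Weil pairing and put
\[
F_0:=(\theta\otimes\alpha)\perp(\theta\otimes\beta)\perp(\theta\otimes\alpha\otimes\beta).
\]
Its support is $3R=R+\pi^\star B\in\Pi$, and $\Pf(F_0)\cong\theta^3$. Thus $\theta(F_0)=\theta$. The Riemann--Mumford relation \cite{Mum} says that
\[h^0(\theta)+h^0(\theta\otimes\alpha)+h^0(\theta\otimes\beta)+h^0(\theta\otimes\alpha\otimes\beta)\]
is odd. So $F_0$ has type $(\theta,1)$.
\end{exa}

\section{Isotropic subsheaves of skew sheaves}\label{seciso}
Stability is taken with respect to $R$. A pure sheaf with $\chi=0$ is semistable if and only if all its subsheaves have $\chi\leq0$. The functor $D$ preserves semistability and stability.

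\begin{thm}\label{thmiso}
Let $F$ be a polystable skew sheaf with support in $\Pi$ and $\varepsilon(F)=1$. Then $F$ has no nonzero isotropic subsheaf with $\chi=0$. It is an orthogonal sum of pairwise non-isomorphic stable skew sheaves.
\end{thm}
\begin{proof}
Let $G\subset F$ be maximal among the isotropic subsheaves with $\chi=0$. All subsheaves of $F$ with $\chi=0$ are direct summands, so the usual Witt decomposition gives
\[
F\cong F'\perp\mathbb{H}(G),
\]
where $F'$ has no nonzero isotropic subsheaf with $\chi=0$. The pairing is nonzero, hence perfect, on every stable summand of $F'$. Thus $F'$ is an orthogonal sum of stable skew sheaves. These are pairwise non-isomorphic, since the orthogonal sum of two isomorphic ones contains an isotropic graph.

Suppose that $G\neq0$, and let $Z$ be its support. The support $Z+\iota Z$ of $\mathbb{H}(G)$ contains $R$ with even multiplicity. Hence the support of $F'$ contains $R$. It has degree $6-2\deg Z$, so $\deg Z$ is one or two.

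\smallskip\noindent a) $\deg Z=1$. By Lemma \ref{lemline} there is a line $E\sim R-Z$, and $c_1(F')=R+2E$. Riemann--Roch gives
\[
\chi(\OO_E(-1),F')=-E\cdot(R+2E)=2.
\]
By Serre duality there is a nonzero map, in one direction or the other, between $\OO_E(-1)$ and $F'$. So $\OO_E(-1)$ is one of the stable summands of $F'$, and is a skew sheaf. This contradicts Corollary \ref{corfibre}.

\smallskip\noindent b) $\deg Z=2$. The support of $F'$ is now $R$, so $F'$ is a theta characteristic and $Z\sim R$. Proposition \ref{proppf} gives $\Pf(F)\cong F'\otimes\omega_R$, that is, $\theta(F)=F'$. Since $\chi(G)=0$, we also have
\[
h^0(F)=h^0(F')+h^0(G)+h^1(G)\equiv h^0(F')\pmod 2.
\]
Hence $\varepsilon(F)=0$, a contradiction.
\end{proof}

\begin{cor}\label{corext}
A sheaf $F$ as in Theorem \ref{thmiso} has at most three stable summands. For every decomposition $F=F'\oplus F''$ into nonzero sheaves we have $\dim\Ext^1(F',F'')\geq8$.
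\end{cor}
\begin{proof}
The support of $F$ has degree six, and by Corollary \ref{corfibre} that of each stable summand has degree at least two. The sheaves $F'$ and $F''$ have no common summand, so $\dim\Ext^1(F',F'')=c_1(F')\cdot c_1(F'')$. This expression is symmetric, and we may assume that $e:=\deg c_1(F')$ is $2$ or $3$. By \eqref{eqhodge},
\[c_1(F')\cdot(3R-c_1(F'))\geq6e-e^2\geq8.\qedhere\]
\end{proof}

\section{The moduli space}\label{secmoduli}
Let $M$ be the projective moduli space of semistable one-dimensional sheaves on $S$ with $c_1=3R$ and $\chi=0$. Fix $n\gg0$ and put $\GL:=\GL_{12n}$. Let $Q$ be the scheme of triples $(F,e,e')$, where $F$ is such a sheaf and $e,e'$ are bases of $H^0(F(nR))$ and $H^0((DF)(nR))$. It is a principal $\GL$-bundle over the usual open subset of a Quot scheme, so $M$ is a good quotient of $Q$ by $\GL\times\GL$.

The involution
\[
\tau(F,e,e'):=(DF,e',-e)
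\]
of $Q$ exchanges the actions of the two factors $\GL$. A triple is fixed if and only if there is an isomorphism $\varphi\colon F\to DF$ with $\varphi(e)=e'$ and $D\varphi=-\varphi$. Thus $Q^\tau$ parametrises semistable skew sheaves together with a basis $e$. We define their moduli space as the quotient by the diagonal subgroup:
\[
N:=Q^\tau\git\GL.
\]

We use the following theorem of Luna \cite{Lu2}. Let a reductive group $\mathsf{G}$ act on an affine variety $X$, and let $\mathsf{H}$ be a reductive subgroup with normaliser $\mathsf{N}$. Then $X^{\mathsf{H}}\git\mathsf{N}\to X\git\mathsf{G}$ is finite, and a point of $X^{\mathsf{H}}$ has closed $\mathsf{N}$-orbit if and only if it has closed $\mathsf{G}$-orbit. Apply this to $\langle\tau\rangle\subset(\GL\times\GL)\rtimes\langle\tau\rangle$, over affine open subsets of $M/\tau$. It follows that $N\to M$ is finite. So $N$ is projective, and its points are the isomorphism classes of polystable skew sheaves.

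The condition that the support lie in $\Pi$ is open and closed on $Q^\tau$. On this locus the type is locally constant. Both statements therefore hold on $N$ as well.

\begin{defi}
Fix $\theta$ and $F_0$ as in Example \ref{exatriple}. We denote by $P$ the connected component of $N$ containing $F_0$, and by $f\colon P\to\Pi$ the support morphism.
\end{defi}
All points of $P$ have type $(\theta,1)$, so the results of Section \ref{seciso} apply to them.

For a skew sheaf $F$, the functor $D$ induces an involution of the space $\Ext^1(F,F)$ of first order deformations. We denote it by $\tau$ as well.

\begin{lem}\label{lemsympl}
If $F$ is a theta characteristic of $R$, then $\tau=-1$. For every skew sheaf $F$, the involution $\tau$ preserves the symplectic form on $\Ext^1(F,F)$ given by Serre duality.
\end{lem}
\begin{proof}
The moduli space of stable sheaves with $c_1=R$ and $\chi=0$ is smooth, and $D$ acts on it. The curve $R$ is isolated among the invariant members of $|R|$, and it has finitely many theta characteristics. Each of these is therefore an isolated fixed point, which proves the first claim.

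The symplectic form is the trace of the Yoneda product, with values in $H^2(\OO_S)$. Dualising changes it by a universal sign, and so does $\iota^\star$. Hence $\tau$ multiplies it by a sign independent of $F$. By the first claim this sign is $+1$.
\end{proof}

\begin{prop}\label{proporb}
The scheme $P$ is an irreducible projective orbifold of dimension twelve. Its smooth locus consists of the stable sheaves, and Mukai's form restricts to a symplectic form on it. Its singular locus has codimension eight, and the local groups are $\ZZ/2$ and $(\ZZ/2)^2$. The germ of $P$ at $F_0$ is
\begin{equation}\label{eqgerm}
(\CC^4\oplus\CC^4\oplus\CC^4)/(\ZZ/2)^2,
\end{equation}
where the group acts on the summands by its three nontrivial characters.
\end{prop}
\begin{proof}
Let $F=F_1\perp\dots\perp F_m$ be a point of $P$, decomposed as in Theorem \ref{thmiso}. Then $\Aut(F)=(\CC^\times)^m$, and $\tau$ acts on this torus by inversion. Take a Luna slice $W$ \cite{Lu1} for the action of $(\GL\times\GL)\rtimes\langle\tau\rangle$ at a point of $Q^\tau$ above $F$. Near this point $Q^\tau$ is $\GL\times^{\{\pm1\}^m}W^\tau$. So the germ of $P$ at $F$ is $W^\tau/\{\pm1\}^m$.

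The germ $W$ is a miniversal deformation space of $F$. Embed it in $V:=\Ext^1(F,F)$, equivariantly for $\Aut(F)\rtimes\langle\tau\rangle$, and let $I$ be its ideal. The obstructions lie in the trace-free part of $\Ext^2(F,F)$, which has dimension $m-1$. Thus $I$ has $m-1$ generators, whose quadratic parts are the components of the Yoneda square. These are the components of the moment map for the action of $\Aut(F)/\CC^\times$ on $V$, see \cite[Sect.~3]{KLS}. This action has finite kernel by Corollary \ref{corext}, so the $m-1$ quadrics are linearly independent. Their span is therefore equivariantly isomorphic to $I/\mathfrak{m}I$, where $\mathfrak{m}$ is the maximal ideal.

By Lemma \ref{lemsympl} the involution $\tau$ is symplectic. As it inverts the torus, it changes the sign of the moment map. Consequently $I$ is generated by $\tau$-anti-invariant functions. These vanish on $V^\tau$, so $W^\tau=V^\tau$ as germs.

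Since $\tau$ exchanges opposite weight spaces of the torus, we have
\[
V^\tau\cong\bigoplus_i\Ext^1(F_i,F_i)^\tau\oplus\bigoplus_{i<j}\Ext^1(F_i,F_j).
\]
An element $(\epsilon_i)\in\{\pm1\}^m$ acts trivially on the first sum and by $\epsilon_i\epsilon_j$ on $\Ext^1(F_i,F_j)$. By Corollary \ref{corext} we have $m\leq3$, and every nontrivial element of $\{\pm1\}^m/\pm1$ has a fixed space of codimension at least eight. So $P$ is an orbifold, and it is smooth exactly where $m=1$. There its tangent space $V^\tau$ is a symplectic subspace of $V$. Being normal and connected, $P$ is irreducible.

At $F_0$ the first sum vanishes by Lemma \ref{lemsympl}, and each $\Ext^1(F_i,F_j)$ has dimension $R^2=4$. This gives \eqref{eqgerm}, and with it the dimension of $P$ and of its singular locus.
\end{proof}

\section{The Lagrangian fibration and irreducibility}\label{secfib}
We will use the following description of Mukai's form, see \cite[Sect.~10.3]{HL}. Let $Z$ be a smooth projective variety and let $\mc{F}$ be a coherent sheaf on $Z\times S$ which is a flat family of stable sheaves over a dense open subset of $Z$. Then the pullback of Mukai's form extends to a holomorphic form on $Z$. Up to a nonzero constant its class is
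\begin{equation}\label{eqmukai}
p_{Z\star}\big(\ch_2(\mc{F})\cup p_S^\star\sigma\big).
\end{equation}

\begin{lem}\label{lemsurj}
The morphism $f\colon P\to\Pi\cong\PP^6$ is surjective, and its general fibre is Lagrangian.
\end{lem}
\begin{proof}
Take a subvariety of $P_{\mathrm{reg}}$ along which the support is a fixed curve $Y$. After a generically finite base change and compactification, it is parametrised by a sheaf $\mc{F}$ as above which is supported on $Z\times Y$. The class of $\sigma$ restricts to zero in $H^2(Y,\CC)$, so \eqref{eqmukai} vanishes. Hence the fibres of $f$ in $P_{\mathrm{reg}}$ are isotropic and have dimension at most six. As $P$ is projective of dimension twelve, the lemma follows.
\end{proof}

The change of gluing in the next proof is the one used by Harris \cite{Har} for theta characteristics on nodal curves.

\begin{lem}\label{lemsections}
Let $C\in\Pi^\circ$ and $\varepsilon\in\ZZ/2$. There is a stable skew sheaf of type $(\theta,\varepsilon)$ which is a line bundle on $Y=R+\wC$. It extends to a family of such sheaves over an analytic neighbourhood of $C$ in $\Pi$.
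\end{lem}
\begin{proof}
The line bundle $\OO_{B+C}(-3K)$ has degree twelve on both components and restricts to $\omega_B^3$ on $B$. The kernel of $\Pic^0(B+C)\to\Pic^0(B)$ is connected, hence divisible. So $\OO_{B+C}(-3K)$ has a square root which restricts to $\theta\otimes\omega_B$ on $B$. Let $F$ be its pullback to $Y$. By Example \ref{exaskew} a) it is a skew sheaf, and $\theta(F)=\theta$ by Proposition \ref{proppf} b). The largest subsheaves of $F$ supported on $R$ and on $\wC$ both have $\chi=-4$, so $F$ is stable.

Let $p$ be a point where $R$ and $\wC$ meet transversally. Let $F'$ be obtained from $F$ by changing the sign of the gluing at $p$. This is again a stable skew sheaf with $\theta(F')=\theta$. We claim that $h^0(F)-h^0(F')=\pm1$.

Let $\nu$ be the normalisation of $Y$ at $p$, and put $F_+:=\nu_\star\nu^\star F$ and $F_-:=F\cap F'\subset F_+$. Then $F_+\cong DF_-$ and $\chi(F_-)=-1$, so
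\[h^0(F_+)=h^1(F_-)=h^0(F_-)+1.\]
Thus the image of $H^0(F_+)$ in $F_+/F_-=F(p)\oplus F(p)$ is a line. Let $s$ be a section of $F_+$ with image $(s_1,s_2)$. The residue theorem for the form $b'(s,s)$ from the proof of Proposition \ref{propparity} gives $s_1^2=s_2^2$. So the line is exactly one of $F/F_-$ and $F'/F_-$, which proves the claim.

Both the square root and the node $p$ extend to nearby curves. This gives the required families.
\end{proof}

\begin{lem}\label{lemfibre}
For $C\in U$ the fibre $f^{-1}(C)$ is a torsor under an abelian variety of dimension six. Its fundamental group is a quotient of $H_1(\wC,\ZZ)$, compatibly with monodromy.
\end{lem}
\begin{proof}
The curve $Y=R+\wC$ is nodal, and all its nodes lie on $R$. A skew sheaf with support $Y$ has fibres of dimension one or two along $R$. By Corollary \ref{corfibre} it is a line bundle.

Let $\mc{J}$ be the kernel of $\Pic^0(Y)\to\Pic^0(R)$. By Example \ref{exaskew} a), the skew sheaves on $Y$ with $\theta(F)=\theta$ form a torsor under the kernel of $1+\iota^\star$ on $\mc{J}$. The group $\mc{J}$ is the generalised Jacobian of $\wC$ with modulus $\wC\cap R$. It is an extension of $\Pic^0(\wC)$ by a torus $(\CC^\times)^7$ on which $\iota$ acts trivially. So the kernel of $1+\iota^\star$ lies in the maximal compact subgroup $(\Lambda\otimes\RR)/\Lambda$, where $\Lambda=H_1(\wC\setminus R,\ZZ)$.

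The map $\wC\setminus R\to C\setminus B$ is a connected étale double cover, and $\pi_1(C\setminus B)$ is free of rank thirteen. Choose free generators of which only the first has nontrivial monodromy. This shows that, as a module over the group ring of $\langle\iota\rangle$,
\[
\Lambda\cong\ZZ\oplus\ZZ[\iota]^{12},
\]
with trivial action on the first summand. Hence the kernel of $1+\iota^\star$ has two connected components. Its identity component is an abelian sixfold with fundamental group $(1-\iota)\Lambda$. The loops around the punctures are $\iota$-invariant, so $1-\iota$ induces a surjection $H_1(\wC,\ZZ)\to(1-\iota)\Lambda$.

By Lemma \ref{lemsections} the two components of the torsor are distinguished by $\varepsilon$. The fibre $f^{-1}(C)$ is nonempty by Lemma \ref{lemsurj}, so it is the component with $\varepsilon=1$.
\end{proof}

In particular, every skew sheaf of type $(\theta,1)$ with support in $U$ belongs to $P$. As $P$ is a connected component of $N$, the families of Lemma \ref{lemsections} with $\varepsilon=1$ are local sections of $P_{\mathrm{reg}}\to\Pi$. Such sections exist at every point of $\Pi^\circ$.

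\begin{prop}\label{proppi}
The smooth locus of $P$ is simply connected.
\end{prop}
\begin{proof}
Shrink $U$ so that $f^{-1}(U)\to U$ is a fibre bundle, and let $X$ be a fibre. The map $\pi_1(f^{-1}(U))\to\pi_1(P_{\mathrm{reg}})$ is surjective. So the image of $\pi_1(X)$ is normal in $\pi_1(P_{\mathrm{reg}})$, and the quotient by it is a quotient of $\pi_1(U)$.

The group $\pi_1(U)$ is normally generated by small loops around the divisorial components of $\Pi\setminus U$. Each of these components meets $\Pi^\circ$ by Lemma \ref{lemcodim}. A local section therefore lifts each such loop to a loop which is contractible in $P_{\mathrm{reg}}$. Hence $\pi_1(X)\to\pi_1(P_{\mathrm{reg}})$ is surjective.

In particular $\pi_1(P_{\mathrm{reg}})$ is abelian. Monodromy acts on $\pi_1(X)$ by conjugation in $\pi_1(f^{-1}(U))$, so this surjection factors through the coinvariants. These vanish by Lemmas \ref{lemfibre} and \ref{lemcoinv}.
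\end{proof}

\begin{thm}\label{thmmain}
The variety $P$ is a projective irreducible symplectic orbifold of dimension twelve. Its singular locus is nonempty of codimension eight, it has a Lagrangian fibration over $\PP^6$, and $b_2(P)\geq16$.
\end{thm}
\begin{proof}
It remains to prove the uniqueness of the two-form and the bound on $b_2$. By Campana's theorem \cite{Cam}, a compact Kähler orbifold with trivial first Chern class has a finite quasi-étale cover which is a product of a torus, Calabi--Yau orbifolds of dimension at least three and irreducible symplectic orbifolds. By Proposition \ref{proppi}, $P$ itself is such a product, and there is no torus factor.

Suppose that $P$ is a product of two orbifolds of positive dimension. A quotient singularity determines the underlying representation of a finite group without reflections \cite{Pri}. So the representation in \eqref{eqgerm} would be that of a product $\Gamma_1\times\Gamma_2$ on a sum $V_1\oplus V_2$ of nonzero spaces, with $\Gamma_i$ acting only on $V_i$. There are no invariant vectors, so both groups would have order two. Then only two distinct characters would occur, whereas \eqref{eqgerm} has three. Thus $P$ has a single factor. It carries a symplectic form, so it is irreducible symplectic.

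Let $Z\to P$ be a resolution which is an isomorphism over $P_{\mathrm{reg}}$. Extend a quasi-universal family on $P_{\mathrm{reg}}\times S$ to $Z\times S$. Formula \eqref{eqmukai} defines a morphism of rational Hodge structures from the transcendental part of $H^2(S,\QQ)$ to $H^2(Z,\QQ)$, which is nonzero on $\sigma$. The source is irreducible of dimension $14$, so the morphism is injective. Since $P$ has quotient singularities, $H^2(Z,\QQ)$ is the direct sum of $H^2(P,\QQ)$ and the span of the exceptional divisors. So the transcendental part of $H^2(P,\QQ)$ has dimension at least $14$. An ample class and $f^\star\OO(1)$ are two further independent classes.
\end{proof}

\begin{cor}
The orbifold $P$ is terminal. It has no symplectic resolution, no smoothing and no nontrivial connected quasi-étale cover.
\end{cor}
\begin{proof}
Every nontrivial element of a local group has age at least four, so $P$ is terminal. It is $\QQ$-factorial and singular, hence has no crepant resolution. By Namikawa's theorem \cite{Nam}, all small flat deformations of a projective $\QQ$-factorial terminal symplectic variety are locally trivial. The last assertion is Proposition \ref{proppi}.
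\end{proof}

\section{The case of even parity}\label{seceven}
The hypothesis $\varepsilon=1$ cannot be dropped from Theorem \ref{thmiso}, whichever theta characteristic is chosen.

\begin{prop}
For every theta characteristic $\theta$ of $R$ there is a polystable skew sheaf of type $(\theta,0)$ with infinitely many automorphisms preserving the pairing.
\end{prop}
\begin{proof}
Let $G$ be a line bundle of degree two on a smooth member of $|R|$. It is stable with $\chi(G)=0$. The skew sheaf $\theta\perp\mathbb{H}(G)$ is polystable and has support in $\Pi$. The computation in case b) of Theorem \ref{thmiso} shows that its type is $(\theta,0)$. For every $\lambda\in\CC^\times$, the automorphism $(1,\lambda,\lambda^{-1})$ of $\theta\oplus G\oplus DG$ preserves the pairing.
\end{proof}

\end{document}
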